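\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Gnp}{G_{n,p}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\by}{\mathbf y}
\newcommand{\E}{\mathbb E}

\title{The hitting time of spanning universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $\Delta\ge2$ we determine when the random graph process first contains all graphs with $n$ vertices and maximum degree at most $\Delta$. With high probability this happens at the very step at which every vertex comes to lie in a copy of $K_{\Delta+1}$ (every vertex but one, if $\Delta+1$ does not divide $n$). In particular, $(\Delta!\,n^{-\Delta}\log n)^{2/(\Delta(\Delta+1))}$ is a sharp threshold for universality, which confirms a conjecture stated by Ferber, Kronenberg and Luh. For $\Delta\ge3$ the previous bounds were $n^{-1/(\Delta-1/2)+o(1)}$, due to Ferber and Nenadov, and $n^{-2/(\Delta+2)+o(1)}$, due to Campos, Morris, Morris and Riordan. The new ingredients are a strengthening of a probability bound of Campos and Cheng and a robust form of Kahn's hitting time theorem for hypergraph matchings.
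\end{abstract}

\section{Introduction}

Let $\Gnp$ be the graph on the vertex set $[n]$ in which each pair is an edge with probability $p$, independently of the others. A basic question about this model is how large $p$ has to be for a given increasing property to hold with high probability (w.h.p.), that is, with probability tending to $1$ as $n\to\infty$. It can be answered at three levels of precision. A function $p^*$ is a \emph{threshold} if the property w.h.p.\ fails for $p\ll p^*$ and w.h.p.\ holds for $p\gg p^*$. The threshold is \emph{sharp} if the same is true for $p\le(1-\eps)p^*$ and $p\ge(1+\eps)p^*$, for every fixed $\eps>0$. The most precise answer concerns the \emph{random graph process} $G_0\subseteq G_1\subseteq\cdots$, in which the edges of $K_n$ arrive one at a time in a uniformly random order. It identifies the \emph{hitting time}, the first step at which the property holds.

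Consider first the property of containing one prescribed spanning graph of maximum degree $\Delta$. Alon and F\"uredi \cite{AF} proved that $p\ge n^{-1/\Delta+o(1)}$ suffices. The hardest graph turns out to be the \emph{$K_{\Delta+1}$-factor}, a partition of the vertices into cliques of size $\Delta+1$. Johansson, Kahn and Vu \cite{JKV} showed that its threshold is
\begin{equation}\label{eq:pDelta}
 p_\Delta=\left(\Delta!\,n^{-\Delta}\log n\right)^{\frac{2}{\Delta(\Delta+1)}},
\end{equation}
and by the work of Frankston, Kahn, Narayanan and Park \cite{FKNP} no graph of maximum degree $\Delta$ has a larger one. Kahn \cite{Kahn1,Kahn2} found the sharp threshold and the hitting time for perfect matchings in random hypergraphs. Couplings of Riordan \cite{Riordan} and Heckel \cite{Heckel} transfer the first of these results to clique factors, and Heckel, Kaufmann, M\"uller and Pasch \cite{HKMP} transferred the second.

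This paper is about containing all such graphs at once. Write $\cH(n,\Delta)$ for the family of graphs with at most $n$ vertices and maximum degree at most $\Delta$, and call a graph \emph{$\cH(n,\Delta)$-universal} if it contains a copy of each of them. It is a long-standing conjecture, stated explicitly by Ferber, Kronenberg and Luh \cite{FKL}, that $p_\Delta$ is a threshold for this property as well. They proved it for $\Delta=2$. For general $\Delta$, the bound $n^{-1/\Delta+o(1)}$ was obtained by Alon et al.\ \cite{ACKRRS} for almost-spanning graphs and by Dellamonica, Kohayakawa, R\"odl and Ruci\'nski \cite{DKRR} for spanning ones. Conlon, Ferber, Nenadov and \v Skori\'c \cite{CFNS} improved the former to $n^{-1/(\Delta-1)+o(1)}$. Ferber and Nenadov \cite{FN} improved the latter, showing that for $\Delta\ge3$ it is enough to have $p\ge(n^{-1}\log^3n)^{1/(\Delta-1/2)}$.

Very recently, Campos, Morris, Morris and Riordan \cite{CMMR} reached $p\ge n^{-2/(\Delta+2)+\eps}$, using a new container theorem of Campos and Cheng \cite{CC}. More generally, they proved that for $p\ge n^{-1/\lambda+\eps}$ the random graph contains all bounded-degree spanning graphs of $2$-density at most $\lambda$. They conjectured that the $2$-density can be replaced by the \emph{$1$-density}
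\[
 m_1(H)=\max\left\{\frac{e(F)}{v(F)-1}\colon F\subseteq H,\ v(F)\ge2\right\},
\]
and showed that this would follow from a conjectured strengthening of the probability bound in \cite{CC}. We prove that strengthening up to a logarithmic factor (Theorem~\ref{thm:cover}), which is enough to give our first result.

\begin{theorem}\label{thm:m1}
Let $\Delta\ge2$, $\lambda\ge1$ and $\eps>0$ be fixed, and let $p\ge n^{-1/\lambda+\eps}$. Then w.h.p.\ $\Gnp$ contains every graph $H\in\cH(n,\Delta)$ with $m_1(H)\le\lambda$.
\end{theorem}

Every $H\in\cH(n,\Delta)$ has $m_1(H)\le(\Delta+1)/2$, so Theorem~\ref{thm:m1} already gives the conjectured exponent $2/(\Delta+1)$. Our main result goes further and identifies the hitting time. Put $\sigma=0$ if $\Delta+1$ divides $n$, and $\sigma=1$ otherwise.

\begin{theorem}\label{thm:main}
Let $\Delta\ge2$ be fixed, and let $T$ be the first step of the random graph process at which all but at most $\sigma$ vertices lie in a copy of $K_{\Delta+1}$. Then w.h.p.\ $G_T$ is $\cH(n,\Delta)$-universal and $G_{T-1}$ is not.
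\end{theorem}

\begin{corollary}\label{cor:window}
Let $\Delta\ge2$ and $c\in\mathbb R$ be fixed, and let $\binom{n-1}{\Delta}p^{\binom{\Delta+1}2}=\log n+c+o(1)$. Then
\[
 \Pr\left[\Gnp\text{ is $\cH(n,\Delta)$-universal}\right]=(1+\sigma e^{-c})\,e^{-e^{-c}}+o(1).
\]
In particular, $p_\Delta$ is a sharp threshold for $\cH(n,\Delta)$-universality.
\end{corollary}

Theorem~\ref{thm:m1} leaves polynomial room for graphs without a $K_{\Delta+1}$. The remaining difficulty lies in graphs made of many cliques and a small but arbitrary remainder. To handle them we show that the clique factor at the hitting time survives the deletion of any subset of a given set of size $n^{1-\eta}$, subject to divisibility (Theorem~\ref{thm:robust}). Besides standard inequalities we use three results from the literature: one from each of the preprints \cite{CC,CMMR}, and the coupling from \cite{HKMP}.

These three results are stated in Section~\ref{sec:prelim}. Section~\ref{sec:cover} contains the probability bound, Section~\ref{sec:m1} the proof of Theorem~\ref{thm:m1}, and Section~\ref{sec:main} the proof of Theorem~\ref{thm:main}. We close with some open questions. Routine estimates are verified in the appendix.

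\section{Notation and preliminaries}\label{sec:prelim}

Throughout, $r=\Delta+1\ge3$ is fixed, $n$ is large, logarithms are natural and $\ell=\log n$. For a set $A$ and an element $v$ we abbreviate $A\cup\{v\}$ and $A\setminus\{v\}$ to $A+v$ and $A-v$. A hypergraph is identified with its set of edges, and $\cG[A]$ and $\cG-A$ are the subhypergraphs induced on $A$ and on its complement. We use the inequalities of Chernoff, Harris and Janson (see \cite{JLR}), including the bound
\begin{equation}\label{eq:tail}
 \Pr[X\ge x]\le\left(e\,\E X/x\right)^x
\end{equation}
for a binomial random variable $X$ and $x>0$.

\subsection{Covers}

Let $\cF$ be a hypergraph on a finite set $V$. A subset of $V$ is \emph{independent} if it contains no edge of $\cF$. A \emph{cover} of $\cF$ is a family $\cC$ of non-empty subsets of $V$ such that every edge of $\cF$ contains a member of $\cC$. Its \emph{$q$-weight} is $w_q(\cC)=\sum_{S\in\cC}q^{|S|}$. We write $V_p$ for the random subset of $V$ that contains each element independently with probability $p$.

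The following is \cite[Theorem~1.2]{CC}, in the form given in \cite[Theorem~2.1]{CMMR}. It builds on the work of Park and Pham \cite{PP} and of Campos and Samotij \cite{CS}.

\begin{theorem}[Campos and Cheng]\label{thm:CC}
Let $\cF$ be a hypergraph on a set $V$ of $N$ vertices, let $0<q<\delta<1/2$, and let $2^{12}\delta^{-1}\log(1/\delta)(\log N)^2q\le p\le1$. If every cover of $\cF$ has $q$-weight at least $4\delta qN$, then $V_p$ is independent with probability at most $e^{-\delta pN}$.
\end{theorem}

For graphs $G$ and $H$ on $[n]$, let $\cF_H(G)$ be the hypergraph on the ground set $E(K_n)$ whose edges are the sets $E(H')\setminus E(G)$, where $H'$ ranges over the copies of $H$ in $K_n$. The next statement is the combination of Lemmas~2.9 and~2.10 of \cite{CMMR}, with their parameters set to $m=n$ and $\delta=1/\log n$.

\begin{lemma}[Campos, Morris, Morris and Riordan]\label{lem:CMMR}
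Let $\Delta\ge2$ and $\eps>0$ be fixed, and let $\omega=n^\eps$, $p=p(n)$ and $q=\omega^{-6}p$. W.h.p.\ $G=\Gnp$ has the following property. If $H$ is an $n$-vertex graph of maximum degree at most $\Delta$ such that
\[
 n^{v(F)}p^{e(F)}\ge\omega^{8e(F)}n\qquad\text{for every $F\subseteq H$ with $e(F)\ge1$},
\]
then every cover of $\cF_H(G)$ has $q$-weight at least $n/\log n$.
\end{lemma}

\subsection{The graph and hypergraph processes}

We generate the random graph process by giving each pair an independent uniform \emph{label} in $[0,1]$, and write $G(p)$ for the graph of pairs with label at most $p$. A vertex is \emph{bare} if it lies in no copy of $K_r$. For $i\in\{0,1\}$, let $\tau_i$ be the least $p$ for which $G(p)$ has at most $i$ bare vertices.

Similarly, we give each $r$-subset of $[n]$ an independent uniform label. Let $\cG(d)$ be the hypergraph of $r$-sets with label at most $d/\binom{n-1}{r-1}$, so that $d$ is the expected degree. Let $\cG_*$ be the first hypergraph of this process with no isolated vertex.

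\begin{theorem}[{Heckel, Kaufmann, M\"uller and Pasch \cite[Theorem~1.6]{HKMP}}]\label{thm:HKMP}
For every $r\ge3$ the two processes can be coupled so that w.h.p.\ every edge of $\cG_*$ is the vertex set of a clique in $G(\tau_0)$.
\end{theorem}

\subsection{Properties of random graphs and hypergraphs}

The two lemmas below are standard (for the first, see \cite{Spencer}) and are proved in the appendix. Put $\mu(p)=\binom{n-1}{r-1}p^{\binom r2}$.

\begin{lemma}\label{lem:bare}
\begin{enumerate}[(a)]
\item If $k$ is fixed and $\mu(p)=\Theta(\ell)$, then $k$ given vertices are all bare in $G(p)$ with probability $(1+o(1))e^{-k\mu(p)}$.
\item Let $K\to\infty$ with $K\le\log\ell$, and define $p_\pm$ by $\mu(p_\pm)=\ell\pm K$. Then w.h.p.\ $p_-<\tau_1\le\tau_0\le p_+$.
\end{enumerate}
\end{lemma}

Let $\cG_0=\cG(\ell/4)$, let $\pi_0=\ell/\big(4\binom{n-1}{r-1}\big)$ be its edge probability, and let $j_0=\lceil n\ell^{-1/r}\rceil$.

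\begin{lemma}\label{lem:typical}
Fix $0<\eta\le1/40$ and let $Y\subseteq[n]$ be a given set with $|Y|\le n^{1-\eta}$. W.h.p.\ the following hold.
\begin{enumerate}[(P1)]
\item $\cG(\ell/2)\subseteq\cG_*\subseteq\cG(2\ell)$, and $\cG(2\ell)$ has maximum degree at most $10\ell$.
\item For $1\le m\le n^{1-\eta/2}$, the union of any $m$ edges of $\cG(2\ell)$ has more than $(r-5/4)m$ vertices.
\item Every set of $u\ge j_0$ vertices contains at least $\frac12\pi_0\binom ur$ edges of $\cG_0$.
\item At most $n^{1-\eta}$ vertices have degree less than $\ell/8$ in $\cG_0$.
\item There is a set $W\subseteq[n]\setminus Y$ with $|W|\le n^{1-\eta}$ such that $\cG_*[W]$ has a perfect matching, and every $v\notin W$ lies in at least $4r$ edges of $\cG_*$ that are disjoint from $(W\cup Y)-v$.
\end{enumerate}
\end{lemma}

\section{Hypergraphs with no light cover}\label{sec:cover}

The singletons form a cover of weight $qN$. Theorem~\ref{thm:CC} is efficient when no cover is much lighter than this one, but if some cover has weight about $\delta qN$ then it requires $p/q\ge1/\delta$. This is why the $2$-density appears in \cite{CMMR}. Campos and Cheng \cite[Conjecture~1.3]{CC}, following a question from \cite{CS}, conjectured that the dependence on $\delta$ can be removed. We show that it can.

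\begin{theorem}\label{thm:cover}
There is an absolute constant $C$ with the following property. Let $\cF$ be a hypergraph on a set $V$ of $N\ge2$ vertices, let $0<q\le w$, and let $C(\log N)^2q\le p\le1$. If every cover of $\cF$ has $q$-weight at least $w$, then
\[
 \Pr[V_p\text{ is independent}]\le\exp\left(-\frac{wp}{240q}\right).
\]
\end{theorem}

The idea is to superimpose many copies of $\cF$ on one ground set, so that the weights of their covers add up and Theorem~\ref{thm:CC} applies with constant $\delta$. Harris' inequality then gives a bound for a single copy. The weights add up only if a member of a cover cannot help many copies at once. For sets of size at least two we achieve this by making the copies overlap little. Singletons are necessarily shared, and we make them harmless by replacing each vertex of each copy with a line of an affine plane. (Replacing vertices by clones was used for another purpose by Przyby\l owski and Riordan \cite{PR}.)

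\begin{proof}[Proof of Theorem~\ref{thm:cover}]
We may assume that $\emptyset\notin\cF$, as otherwise no set is independent. The singletons then form a cover, so $q\le w\le qN$. Let $D=\lceil4qN/w\rceil$, and note that $D\le4N$ and $D\le5qN/w$. Choose a prime $M$ with $16N^4\le M\le32N^4$, and put $U=\mathbb F_M^2$ and $t=D\lfloor M/N\rfloor$.

\begin{claim}\label{cl:lines}
There are distinct lines $L_{i,x}$ of the plane $U$, for $i\in[t]$ and $x\in V$, such that
\begin{enumerate}[(a)]
\item for each $i$, the $N$ lines $L_{i,x}$ are parallel;
\item for any two points, there are at most $8$ indices $i$ such that the points lie on $L_{i,x}$ and $L_{i,x'}$ for some $x\ne x'$.
\end{enumerate}
\end{claim}

\begin{proof}
Choose $D$ directions and give $\lfloor M/N\rfloor$ of the indices to each. Independently for each direction, assign lines of that direction to its pairs $(i,x)$ by a uniformly random injection. For two fixed points, each direction contributes at most one index to the count in (b), and does so with probability at most $N/M$. So the count is at least $9$ with probability at most $(DN/M)^9\le M^{-9/2}$. There are fewer than $M^4$ pairs of points.
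\end{proof}

Let $\cF^*$ be the hypergraph on $U$ whose edges are the sets $\{u_x\colon x\in E\}$, where $E\in\cF$, $i\in[t]$ and $u_x\in L_{i,x}$ for every $x\in E$. Put
\[
 q^*=2q/M,\qquad p^*=p/M,\qquad\delta=1/48.
\]

\begin{claim}\label{cl:heavy}
Every cover of $\cF^*$ has $q^*$-weight at least $4\delta q^*M^2=qM/6$.
\end{claim}

\begin{proof}
Suppose that $\cC^*$ is a lighter cover, and let $B$ be the set of points that occur in $\cC^*$ as singletons. Then $|B|<M^2/12$. Call a line \emph{spoiled} if more than half of its points lie in $B$. Two lines share at most one point, so $k=\lfloor M/2\rfloor$ spoiled lines would contain at least $kM/2-\binom k2\ge kM/4\ge M^2/12$ points of $B$. Hence fewer than $M/2$ lines are spoiled. Writing $B_i$ for the set of $x\in V$ such that $L_{i,x}$ is spoiled, we get $\sum_i|B_i|<M/2$.

Fix $i$. For each $x\in V\setminus B_i$ choose $u_x\in L_{i,x}\setminus B$ uniformly and independently. Let $\cC_i$ consist of the singletons of $B_i$ and of all $S\subseteq V\setminus B_i$ with $\{u_x\colon x\in S\}\in\cC^*$. This is a cover of $\cF$. Indeed, if $E\in\cF$ avoids $B_i$, then $\{u_x\colon x\in E\}$ is an edge of $\cF^*$ and so contains a member of $\cC^*$.

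Let $\cC_i^*$ be the family of those members of $\cC^*$ that have at least two points and whose points lie on distinct lines $L_{i,x}$, $x\in V$. Only members of $\cC_i^*$ can be of the form $\{u_x\colon x\in S\}$, and a member $S^*$ is of this form with probability at most $(2/M)^{|S^*|}$. Therefore
\[
 w\le\E\,w_q(\cC_i)\le q|B_i|+w_{q^*}(\cC_i^*).
\]
By Claim~\ref{cl:lines}(b), each set lies in at most $8$ of the families $\cC_i^*$. Summing over $i$ gives $tw<qM/2+8qM/6<2qM$. On the other hand, $t\ge DM/(2N)\ge2qM/w$, a contradiction.
\end{proof}

We have $\log(M^2)=O(\log N)$. So if $C$ is large enough, Theorem~\ref{thm:CC} applies to $\cF^*$ with $q^*$, $p^*$ and $\delta$, and shows that $U_{p^*}$ is independent in $\cF^*$ with probability at most $e^{-pM/48}$.

Let $W_i$ be the set of $x\in V$ such that $L_{i,x}$ meets $U_{p^*}$. Then $U_{p^*}$ is independent in $\cF^*$ if and only if every $W_i$ is independent in $\cF$. By Claim~\ref{cl:lines}(a), $W_i$ is distributed as $V_{p'}$ with $p'=1-(1-p/M)^M\le p$. The $t$ events `$W_i$ is independent' are decreasing in $U_{p^*}$, so Harris' inequality yields
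\[
 \Pr[V_p\text{ is independent}]^t\le e^{-pM/48}.
\]
Since $t\le DM/N\le5qM/w$, the theorem follows.
\end{proof}

\section{Universality for graphs of bounded $1$-density}\label{sec:m1}

We now follow the two-round argument of \cite{CMMR}, with Theorem~\ref{thm:cover} in place of Theorem~\ref{thm:CC}.

\begin{proof}[Proof of Theorem~\ref{thm:m1}]
We may assume that $\eps<1/\lambda$ and, after adding isolated vertices, that every $H$ has vertex set $[n]$. Let $\omega=n^{\eps/9}$, $p_1=\omega^8n^{-1/\lambda}$ and $q=\omega^{-6}p_1$. As $2p_1\le p$, it suffices to find the graphs in the union of two independent copies $G'$ and $G''$ of $G_{n,p_1}$.

If $m_1(H)\le\lambda$, then every $F\subseteq H$ with at least one edge has $v(F)-1\ge e(F)/\lambda$, and hence $n^{v(F)}p_1^{e(F)}\ge\omega^{8e(F)}n$. By Lemma~\ref{lem:CMMR}, w.h.p.\ $G'$ is such that, for all these $H$, every cover of $\cF_H(G')$ has $q$-weight at least $n/\ell$. Fix such a $G'$. If $G'\cup G''$ has no copy of $H$, then $E(G'')$ is independent in $\cF_H(G')$. By Theorem~\ref{thm:cover} this has probability at most $\exp(-\omega^6n/(240\ell))$. A union bound over the at most $n^{\Delta n}$ graphs $H$ completes the proof.
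\end{proof}

The consequence we need is that $K_r$-free graphs appear well before the clique factor, even inside much smaller vertex sets.

\begin{lemma}\label{lem:free}
Let $\eta=1/(2r^3)$, $p_2=n^{-2/r-\eta}$ and $n^{1-\eta}/4\le k\le n$. With probability at least $1-n^{-2}$, the graph $G_{k,p_2}$ contains every $K_r$-free member of $\cH(k,\Delta)$.
\end{lemma}

\begin{proof}
Let $F$ be a $K_r$-free graph with $v\ge2$ vertices and maximum degree at most $r-1$. The ratio $e(F)/(v-1)$ is at most $(r-1)/2$ if $v<r$, at most $r/2-1/(r-1)$ if $v=r$, and at most $(r-1)(r+1)/(2r)$ if $v>r$. So all the graphs in question have $1$-density at most $\lambda=(r^2-1)/(2r)$. Since $1/\lambda>2/r+4\eta$, we have
\[
 p':=k^{-1/\lambda+\eta}\le k^{-2/r-3\eta}\le4n^{-2/r-2\eta}.
\]
Thus $G_{k,p_2}$ contains the union of $\lceil3\ell\rceil$ independent copies of $G_{k,p'}$. By Theorem~\ref{thm:m1}, each of them has the desired property with probability at least $1/2$.
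\end{proof}

\section{Universality for bounded-degree graphs}\label{sec:main}

In a graph $H$ of maximum degree at most $r-1$, every copy of $K_r$ is a component. So $H$ is a disjoint union of copies of $K_r$ and a $K_r$-free graph $H'$. Treating the cliques separately goes back to the case $\Delta=2$ in \cite{FKL}. Our plan is as follows.

\begin{enumerate}
\item Set aside a copy of $G_{n,p_2}$ for embedding $H'$. It is so sparse that w.h.p.\ it does not change the hitting time.
\item If $H'$ is large, take a clique factor in the rest of the graph, discard the right number of cliques, and embed $H'$ on the freed vertices using Lemma~\ref{lem:free}.
\item If $H'$ is small, embed it somewhere inside a set $Y$ of size about $n^{1-\eta}$. We have no control over which vertices of $Y$ are used, so we need a clique factor on the complement of every possible choice.
\end{enumerate}

The property needed in the last step resembles the robustness of the absorbing structures in \cite{Montgomery,FN}.

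\begin{definition}
A set $Y\subseteq V(G)$ is \emph{flexible} in a graph $G$ if $G-Y'$ has a $K_r$-factor for every $Y'\subseteq Y$ such that $r$ divides $v(G)-|Y'|$.
\end{definition}

We obtain flexible sets from the following theorem, whose proof occupies Section~\ref{sec:robust}.

\begin{theorem}\label{thm:robust}
Fix $r\ge3$ and $\eta>0$, and let $Y\subseteq[n]$ be a given set with $|Y|\le n^{1-\eta}$. Then w.h.p.\ $\cG_*-Y'$ has a perfect matching for every $Y'\subseteq Y$ such that $r$ divides $n-|Y'|$.
\end{theorem}

Until Section~\ref{sec:robust}, let $\eta$ and $p_2$ be as in Lemma~\ref{lem:free} and put $y=\lfloor n^{1-\eta}\rfloor$.

\begin{lemma}\label{lem:flexible}
For $i\in\{0,1\}$, w.h.p.\ there is a set $Z$ of at most $i$ vertices such that $G(\tau_i)-Z$ has a flexible set of size $y$.
\end{lemma}

\begin{proof}
For $i=0$ this is immediate from Theorems~\ref{thm:robust} and~\ref{thm:HKMP}. Let $i=1$. For a vertex $z$, consider the process induced on $[n]-z$, and let $\cA_z$ be the event that it has no flexible set of size $y$ at the moment when it loses its last bare vertex. The same two theorems, applied with $n-1$ vertices and $\eta/2$, give $\alpha:=\Pr[\cA_z]=o(1)$. Choose $K$ in Lemma~\ref{lem:bare}(b) to grow so slowly that $e^K\sqrt\alpha\to0$.

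Let $g$ be the conditional probability that $z$ is bare in $G(p_-)$, given the labels of the pairs that avoid $z$. Then $\E g^2$ is the probability that two given vertices of $G_{n+1,p_-}$ are both bare, conditioned on their being non-adjacent. By Lemma~\ref{lem:bare}(a) this is at most $(1+o(1))e^{2K}/n^2$. The Cauchy--Schwarz inequality now gives
\[
 \Pr[\cA_z\text{ holds and $z$ is bare in }G(p_-)]=\E[g\mathbf 1_{\cA_z}]\le(1+o(1))\sqrt\alpha\,e^K/n=o(1/n).
\]
So w.h.p.\ $\cA_z$ fails for every bare vertex $z$ of $G(p_-)$, and also $\tau_1>p_-$.

If $G(\tau_1)$ has no bare vertex, then $\tau_1=\tau_0$ and we use the case $i=0$. Otherwise it has exactly one bare vertex $z$. This vertex is bare in $G(p_-)$, and $G(\tau_1)-z$ has no bare vertex. Flexibility is preserved when edges are added, so we can take $Z=\{z\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p_\pm$ be as in Lemma~\ref{lem:bare}(b) with $K=\log\ell$, so that w.h.p.\ $p_-<\tau_\sigma\le p_+$.

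\medskip\noindent\textbf{The graph $G_{T-1}$.}
If $r$ divides $n$, then $G_{T-1}$ has a bare vertex and therefore no $K_r$-factor. Otherwise let $H_0$ be the disjoint union of $\lfloor n/r\rfloor$ copies of $K_r$ and one clique on the remaining vertices. In a graph on $[n]$ that contains $H_0$, any two bare vertices are adjacent. By Harris' inequality and Lemma~\ref{lem:bare}(a), the expected number of edges of $G(p_+)$ whose ends are both bare in $G(p_-)$ is $O(p_+e^{2K})=o(1)$. So w.h.p.\ $G_{T-1}$, which has at least two bare vertices, does not contain $H_0$.

\medskip\noindent\textbf{Set aside a random graph.}
Let $\Gamma$ be a copy of $G_{n,p_2}$ independent of the labels. List the edges of $\Gamma$ in a uniformly random order, followed by all other pairs in the order of their labels. By symmetry the resulting order is uniform, so we may use it to define the process $(G_t)$ for the rest of the proof. Each graph $\Gamma\cup G(p)$ occurs in this process.

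Consider the vertices that are bare in $G(p_-)$ but lie in a copy of $K_r$ in $\Gamma\cup G(p_+)$ that uses an edge of $\Gamma$. By Harris' inequality and Lemma~\ref{lem:bare}(a), their expected number is
\[
 O\left(e^K\cdot n^{r-1}p_2\,(p_++p_2)^{\binom r2-1}\right)=O\left(\ell^2n^{-\eta}\right)=o(1).
\]
Hence w.h.p.\ the graphs $G(p)$ and $\Gamma\cup G(p)$ have the same bare vertices for all $p\in[p_-,p_+]$. It follows that w.h.p.\ $G_T=\Gamma\cup G(\tau_\sigma)$.

\medskip\noindent\textbf{Choose the host sets.}
Reveal $G=G(\tau_\sigma)$. By Lemma~\ref{lem:flexible} we may assume that $Y$ is a flexible set of size $y$ in $G-Z$, where $|Z|\le\sigma$. For each $1\le k\le n$ with $k\equiv n\pmod r$ we choose a set $S_k$, without looking at $\Gamma$.
\begin{itemize}
\item If $k\le y$, let $S_k$ be any set of size $k\lfloor y/k\rfloor$ with $Z\subseteq S_k\subseteq Y\cup Z$.
\item If $k>y$, delete $Z$ and fewer than $r$ vertices of $Y$ so that what remains of $G$ has a $K_r$-factor. Keep $(n-k)/r$ of its cliques, and let $S_k$ be the set of the $k$ vertices outside them.
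\end{itemize}
In both cases $|S_k|\ge y/2$. By Lemma~\ref{lem:free} and a union bound over $k$, w.h.p.\ each $\Gamma[S_k]$ contains all $K_r$-free members of $\cH(|S_k|,\Delta)$.

\medskip\noindent\textbf{Embed $H$.}
Let $H\in\cH(n,\Delta)$, and add isolated vertices so that $v(H)=n$. Write $H$ as the disjoint union of a $K_r$-free graph $H'$ on $k$ vertices and $(n-k)/r$ copies of $K_r$.

If $k=0$, then $\sigma=0$ and $G$ has a $K_r$-factor. If $k>y$, we embed $H'$ in $\Gamma[S_k]$ and use the cliques that were kept. Finally let $1\le k\le y$. The graph $\Gamma[S_k]$ contains $\lfloor y/k\rfloor$ disjoint copies of $H'$, and together they use all of $S_k$. Since $|Z|\le1$, one of them has vertex set $Z\cup Y'$ for some $Y'\subseteq Y$. By flexibility $G-Z-Y'$ has a $K_r$-factor, which completes a copy of $H$ in $\Gamma\cup G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:window}]
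By Lemma~\ref{lem:bare}(a) and the method of moments, the number of bare vertices of $G(p)$ converges in distribution to a Poisson variable with mean $e^{-c}$. By Theorem~\ref{thm:main}, w.h.p.\ $G(p)$ is universal exactly when this number is at most $\sigma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:robust}}\label{sec:robust}

We may assume that $\eta\le1/40$. A union bound over the sets $Y'$ is out of the question, since each fails with at least polynomially small probability. Nor can we use small absorbers: by (P2), two perfect matchings of the same vertex set differ in more than $n^{1-\eta/2}$ edges.

Instead we show that the absence of a perfect matching can always be blamed on a single vertex. Either this vertex has low degree, or the edges at it are a very atypical sample given the rest of the hypergraph. We then match this vertex, delete the edges used, and find a new vertex to blame. The probabilities of these events multiply, and after $O(n^{1-\eta})$ steps they are small enough to pay for the choice of $Y'$.

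The use of entropy, and of the edges at a vertex as a random sample, comes from Johansson, Kahn and Vu \cite{JKV} and Kahn \cite{Kahn1,Kahn2}. We combine it with sprinkling in the manner of P\'osa \cite{Posa}. We start with the entropy step.

\begin{lemma}\label{lem:entropy}
For all $C,\delta>0$ there is $\rho>0$ such that the following holds for large $n$. Let $\cG$ be an $r$-uniform hypergraph on $[n]$ with maximum degree at most $10\ell$, and let $\cM$ be a family of at least $e^{-Cn}\ell^{n/r}$ matchings of $\cG$. Call an edge \emph{popular} if it belongs to at least $|\cM|/\ell^2$ of them. Then all but at most $\delta n$ vertices lie in at least $\rho\ell$ popular edges.
\end{lemma}

\begin{proof}
Choose $M\in\cM$ uniformly, and let $M_v$ be the edge of $M$ containing $v$, or $\emptyset$ if there is none. The variable $M_v$ records which of the edges at $v$ belong to $M$, and each edge has $r$ vertices. So Shearer's inequality \cite{CGFS} gives $r\log|\cM|\le\sum_v\mathbb H(M_v)$, where $\mathbb H$ denotes entropy.

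For every $v$ we have $\mathbb H(M_v)\le\log(11\ell)$. Moreover, $M_v$ is an unpopular edge with probability at most $10/\ell$. So if $v$ lies in fewer than $\rho\ell$ popular edges, then $\mathbb H(M_v)\le\log(\rho\ell+1)+o(1)\le\log(2\rho\ell)$. If there were more than $\delta n$ such vertices, we would get
\[
 n\log\ell-Crn\le n\log(11\ell)-\delta n\log\frac{11}{2\rho},
\]
which is false when $\rho$ is small enough.
\end{proof}

\medskip\noindent\textbf{Counting near-perfect matchings.}
Let $R=\lfloor n\ell/4\rfloor$. For $0\le t\le R$, let $\cG_t$ be the hypergraph of $r$-sets with label at most $\pi_t=\pi_0+tn^{-r}$. Note that $\cG_R\subseteq\cG(\ell/2)$. For $A\subseteq[n]$, let $\Phi_{t,j}(A)$ be the number of matchings of $\cG_t[A]$ that leave exactly $rj$ vertices of $A$ unmatched. Call $U\subseteq[n]$ \emph{admissible} if $|U|\ge n-n/\ell$ and $r$ divides $|U|$.

Suppose that (P3) holds, and let $U$ be admissible with $|U|=rm$. Choosing edges one at a time, and using $\binom{ri}r\ge i^r$ and $m!/j_0!\ge(m/e)^{m-j_0}$, we find that
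\begin{equation}\label{eq:start}
 \Phi_{0,j_0}(U)\ge\frac1{(m-j_0)!}\prod_{i=j_0+1}^m\frac{\pi_0}2\binom{ri}r\ge\left(\frac{\pi_0m^{r-1}}{2e^r}\right)^{m-j_0}\ge e^{-C_rn}\ell^{n/r}
\end{equation}
for a constant $C_r$ depending only on $r$. The last step holds because $\pi_0m^{r-1}=\Theta(\ell)$ and $m-j_0=n/r-o(n/\log\ell)$.

Put $h=r(r-1)$ and define targets by
\[
 \theta_{j_0}=e^{-C_rn}\ell^{n/r},\qquad\theta_{j-1}=(j/n)^r\,\ell^{-2h}\,\theta_j\quad(1\le j\le j_0).
\]
Then $\theta_0/\theta_{j_0}\ge(j_0/en)^{rj_0}\ell^{-2hj_0}=e^{-o(n)}$, so
\begin{equation}\label{eq:theta}
 \theta_j\ge e^{-(C_r+1)n}\ell^{n/r}\qquad\text{for all }0\le j\le j_0.
\end{equation}

We also fix some constants, all depending only on $r$. For $\rho>0$ let $\beta(\rho)\in(0,1)$ be so small that $(e\,r!\,\beta(\rho)/\rho)^\rho\le e^{-7r^3}$. Set $\rho_1=1/16$, $\beta_1=\beta(\rho_1)$ and $\delta=\beta_1^r/2^{h+1}$. Let $\rho_2$ be given by Lemma~\ref{lem:entropy} for $C_r+1$ and $\delta$, and set $\beta_2=\beta(\rho_2)$.

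\medskip\noindent\textbf{Tests and deviant vertices.}
The following notions depend on a choice of $0\le t\le R$ and $1\le j\le j_0$. Let $A\subseteq[n]$ and $0\le k\le h$.
\begin{itemize}
\item $A$ is \emph{$k$-rich} if $\Phi_{t,j-1}(A)\ge\ell^{2k}\theta_{j-1}$.
\item A tuple $\by\in[n]^k$ is \emph{removable from $A$} if its entries are distinct elements of $A$, and there are at least $(\beta_2n^{r-1}/2)^k$ sequences $(f_1,\dots,f_k)$ of pairwise disjoint $(r-1)$-subsets of $A\setminus\by$ such that $A\setminus(\by\cup f_1\cup\dots\cup f_k)$ is $0$-rich.
\item For a tuple $\by$ of length at most $h$, let $b_A(\by)$ be the proportion of its extensions to a tuple in $[n]^h$ that are not removable from $A$.
\end{itemize}
All three are determined by $\cG_t[A]$.

Let $v\in U\subseteq[n]$. The \emph{tests} at $(U,v)$ are the following families of $(r-1)$-subsets of $U-v$, taken over all choices of $t$ and $j$.
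\begin{enumerate}[(T1)]
\item For each $1\le k\le h$ and each $A\subseteq U$ with $v\in A$ and $|U\setminus A|\le r+rh$: the family of all $f\subseteq A-v$ such that $A\setminus(f+v)$ is $(k-1)$-rich.
\item For each $r$-set $Z\subseteq U$ containing $v$, each $1\le i\le r$ and each $\by\in[n]^{(i-1)(r-1)}$: the family of all $f$ such that $b_{U\setminus Z}(\by,f)>\beta_1^{r-i}/2$, where $f$ is listed in increasing order.
\end{enumerate}
There are fewer than $n^{r^3}$ tests at $(U,v)$, and each is determined by the labels of the $r$-subsets of $U-v$.

\begin{definition}
A vertex $v\in U$ is \emph{deviant in $U$} if there are a test $\cB$ at $(U,v)$ and $i\in\{1,2\}$ such that $|\cB|\le\beta_in^{r-1}$ and $f+v\in\cG_R$ for at least $\rho_i\ell$ sets $f\in\cB$.
\end{definition}

This event depends only on the labels of the $r$-subsets of $U$. Condition on the labels of all $r$-sets that avoid $v$. The tests are then fixed, and for a test of size at most $\beta_in^{r-1}$ the number of $f\in\cB$ with $f+v\in\cG_R$ is binomial with mean at most $r!\,\beta_i\ell$. By \eqref{eq:tail} and the choice of $\beta_i$,
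\begin{equation}\label{eq:deviant}
 \Pr[v\text{ is deviant in }U\mid\text{labels of the $r$-sets avoiding }v]\le2n^{r^3}n^{-7r^3}\le n^{-5r^3}.
\end{equation}

\begin{lemma}\label{lem:blame}
W.h.p.\ the following holds for every admissible set $U$. If $\cG_0[U]$ has minimum degree at least $\ell/16$ and no vertex is deviant in $U$, then $\cG_R[U]$ has a perfect matching.
\end{lemma}

\begin{proof}
For admissible $U$, let $J_t(U)$ be the least $j\le j_0$ with $\Phi_{t,j}(U)\ge\theta_j$, or $j_0+1$ if there is none. This is non-increasing in $t$, and if $J_R(U)=0$ then $\cG_R[U]$ has a perfect matching. We may assume (P1) and (P3), so $J_0(U)\le j_0$ by \eqref{eq:start}.

Suppose that $U$ satisfies the two hypotheses of the lemma, and that $j=J_t(U)\ge1$ for some $t<R$. We show that $\cG_t$ then has the property
\begin{equation}\label{eq:promise}
 \Pr[J_{t+1}(U)<J_t(U)\mid\cG_0,\dots,\cG_t]\ge c,
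\end{equation}
where $c>0$ depends only on $r$. The derivation is deterministic; note that the left-hand side is a function of $\cG_t$ alone. Richness and removability below refer to these $t$ and $j$.

\begin{claim}\label{cl:removable}
Let $0\le k\le h$, and let $A\subseteq U$ be $k$-rich with $|U\setminus A|\le r+r(h-k)$. Then the proportion of tuples in $[n]^k$ that are not removable from $A$ is at most $(2^k-1)\delta$.
\end{claim}

\begin{proof}
We use induction on $k$. The case $k=0$ holds by definition, so let $k\ge1$. By \eqref{eq:theta}, we can apply Lemma~\ref{lem:entropy} to the matchings counted by $\Phi_{t,j-1}(A)$, viewing $\cG_t[A]$ as a hypergraph on $[n]$. An edge $e$ of $\cG_t[A]$ lies in exactly $\Phi_{t,j-1}(A\setminus e)$ of these matchings. So all but at most $\delta n$ vertices $v\in[n]$ lie in at least $\rho_2\ell$ edges $e$ of $\cG_t[A]$ such that $A\setminus e$ is $(k-1)$-rich.

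Fix such a $v$, and let $\cB$ be the test (T1) at $(U,v)$ for $A$ and $k$. At least $\rho_2\ell$ of its members form an edge with $v$. As $v$ is not deviant, $|\cB|>\beta_2n^{r-1}$.

For each $f\in\cB$ the induction hypothesis applies to $A\setminus(f+v)$. By Markov's inequality, all but a $2(2^{k-1}-1)\delta$ proportion of the tuples $\by\in[n]^{k-1}$ are removable from $A\setminus(f+v)$ for at least half of the sets $f\in\cB$. For each such $\by$, the tuple $(v,\by)$ is removable from $A$. The total exceptional proportion is at most $\delta+2(2^{k-1}-1)\delta=(2^k-1)\delta$.
\end{proof}

Summing over the $r$-subsets $Z$ of $U$, we have
\[
 \sum_Z\Phi_{t,j-1}(U\setminus Z)=\binom{rj}r\Phi_{t,j}(U)\ge j^r\theta_j.
\]
So there is a set $Z=\{z_1,\dots,z_r\}$ for which $A=U\setminus Z$ is $h$-rich. By Claim~\ref{cl:removable}, the empty tuple satisfies $b_A(\emptyset)\le\beta_1^r/2$.

We now choose edges $g_i+z_i$ of $\cG_0[U]$, for $i=1,\dots,r$ in turn, so that
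\[
 b_A(g_1,\dots,g_i)\le\beta_1^{r-i}/2.
\]
Given $\by=(g_1,\dots,g_{i-1})$, consider the test (T2) at $(U,z_i)$ for $Z$, $i$ and $\by$. By Markov's inequality it has at most $\beta_1n^{r-1}$ members. Since $z_i$ is not deviant, fewer than $\rho_1\ell=\ell/16$ of them form an edge with $z_i$. The minimum degree condition therefore provides a suitable $g_i$.

The final tuple $\by=(g_1,\dots,g_r)$ has length $h$ and $b_A(\by)\le1/2$, so it is removable from $A$. In particular its entries are distinct elements of $A$, and the edges $g_i+z_i$ form a perfect matching of $Z\cup\by$.

Put $a=(r-1)^2$, so that $h(r-1)=ra$. By removability there are $\Omega(n^{ra})$ sets $F\subseteq A\setminus\by$ of size $ra$ such that $A\setminus(\by\cup F)$ is $0$-rich. Fix a partition of each of them into $a$ sets of size $r$. Only $O(n\ell\cdot n^{r(a-1)})=o(n^{ra})$ of these partitions use an edge of $\cG_t$, and we discard those.

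Given $\cG_0,\dots,\cG_t$, each $r$-set outside $\cG_t$ enters $\cG_{t+1}$ independently, with a probability between $n^{-r}$ and $2n^{-r}$. So $\cG_{t+1}\setminus\cG_t$ equals any one of the remaining partitions with probability at least
\[
 n^{-ra}(1-2n^{-r})^{\binom nr}\ge n^{-ra}/2.
\]
These events are disjoint, so one of them occurs with probability at least some $c=c(r)>0$. When it does, $Z\cup\by\cup F$ has a perfect matching in $\cG_{t+1}$, and hence
\[
 \Phi_{t+1,j-1}(U)\ge\Phi_{t,j-1}\big(A\setminus(\by\cup F)\big)\ge\theta_{j-1}.
\]
This proves \eqref{eq:promise}.

Consequently, if (P1) and (P3) hold and $U$ violates the lemma, then \eqref{eq:promise} holds for all $t<R$. Call the latter event $\cE_U$, and let $X_t$ be the indicator of $J_{t+1}(U)<J_t(U)$. We always have $\sum_tX_t\le j_0+1$. The random variable
\[
 \prod_{t<R}\frac{e^{-X_t}}{\E[e^{-X_t}\mid\cG_0,\dots,\cG_t]}
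\]
has mean $1$, and on $\cE_U$ it is at least $e^{-j_0-1}(1-c/2)^{-R}$. Therefore $\Pr[\cE_U]\le e^{j_0+1-cR/2}=o(2^{-n})$, and a union bound over $U$ finishes the proof.
\end{proof}

It remains to carry out the iteration.

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Assume (P1)--(P5) and the conclusion of Lemma~\ref{lem:blame}, and put $s=\lceil n^{1-\eta}\rceil$. Let $W$ be as in (P5). For each $v\notin W$ fix a family $\cQ(v)$ of exactly $4r$ edges of $\cG_*$ that contain $v$ and are disjoint from $(W\cup Y)-v$.

\begin{claim}\label{cl:match}
For every $B\subseteq[n]\setminus W$ with $|B|\le3s$, the family $\bigcup_{v\in B}\cQ(v)$ contains a matching whose union contains $B$.
\end{claim}

\begin{proof}
We first show that every non-empty $X\subseteq B$ has a vertex $x$ and an edge $e\in\cQ(x)$ such that $e-x$ is disjoint from all edges of $\bigcup_{x'\in X-x}\cQ(x')$. Suppose not, and let $m$ be the size of $\cE=\bigcup_{x\in X}\cQ(x)$, so that $4|X|\le m\le4r|X|$. Each edge of $\cE$ either has two vertices in $X$, or has a vertex outside $X$ that lies in a second edge of $\cE$. Let each vertex outside $X$ divide one unit equally among the edges of $\cE$ containing it. Every edge receives at most $r-3/2$. So the union of $\cE$ has at most $|X|+(r-3/2)m\le(r-5/4)m$ vertices, contradicting (P2).

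By repeatedly removing such a vertex $x$, we can order $B$ as $x_1,x_2,\dots$ and choose $e_i\in\cQ(x_i)$ so that $e_i-x_i$ avoids all edges of $\cQ(x_1),\dots,\cQ(x_{i-1})$. Go through $B$ in this order, and take $e_i$ unless $x_i$ lies in an edge already taken. The result is the required matching.
\end{proof}

Suppose that $Y'\subseteq Y$, that $r$ divides $n-|Y'|$, and that $\cG_*-Y'$ has no perfect matching. We construct vertices $v_1,\dots,v_{3s}$ outside $Y'\cup W$. Given $v_1,\dots,v_{i-1}$, let $M_i$ be the lexicographically first matching in $\cQ(v_1)\cup\dots\cup\cQ(v_{i-1})$ whose union $V(M_i)$ contains these vertices. It exists by Claim~\ref{cl:match}, and it avoids $Y'\cup W$. Put
\[
 U_i=[n]\setminus\big(Y'\cup W\cup V(M_i)\big).
\]
This set is admissible. The hypergraph $\cG_R[U_i]$ has no perfect matching, since together with $M_i$ and a perfect matching of $\cG_*[W]$ it would give one of $\cG_*-Y'$. So by Lemma~\ref{lem:blame} we can choose $v_i\in U_i$ of one of the following types:
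\begin{enumerate}[(I)]
\item $v_i$ has degree less than $\ell/8$ in $\cG_0$;
\item more than $\ell/16$ edges of $\cG_0$ at $v_i$ contain a vertex outside $U_i$;
\item $v_i$ is deviant in $U_i$.
\end{enumerate}
By construction,
\begin{equation}\label{eq:nested}
 v_i\notin U_{i'}\qquad\text{whenever }i<i',
\end{equation}
and in particular the vertices $v_i$ are distinct.

By (P4), at most $s$ of them have type (I). Suppose that $s$ of them have type (II). Let $S$ be the union of $Y$, $W$ and all edges of the families $\cQ(v_i)$, so that $|S|=O(s)$. Then at least $s\ell/(16r)\ge2|S|$ edges of $\cG_0$ have two or more vertices in $S$. The union of $m=2|S|$ of these edges has at most $|S|+(r-2)m=(r-3/2)m$ vertices, contradicting (P2). Hence there is a set $I$ of $s$ indices such that $v_i$ is deviant in $U_i$ for all $i\in I$.

We show that w.h.p.\ no such configuration exists. Its \emph{record} consists of the set $Y'\cup W$, the vertices $v_1,\dots,v_{3s}$, the families $\cQ(v_1),\dots,\cQ(v_{3s})$ and the set $I$. The number of possible records is at most
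\[
 n^{2s}\cdot n^{3s}\cdot n^{12r^2s}\cdot2^{3s}\le n^{13r^2s}.
\]
A record determines the matchings $M_i$ and the sets $U_i$ without any reference to the labels.

Fix a possible record, and let $\cA_i$ be the event that $v_i$ is deviant in $U_i$. By \eqref{eq:nested}, every event $\cA_{i'}$ with $i'>i$ is determined by the labels of the $r$-sets avoiding $v_i$. Applying \eqref{eq:deviant} to the indices of $I$ in increasing order, we obtain
\[
 \Pr\Big[\bigcap_{i\in I}\cA_i\Big]\le n^{-5r^3s}\le n^{-15r^2s}.
\]
A union bound over the records completes the proof.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} shows that, for fixed $\Delta$, the only obstruction to $\cH(n,\Delta)$-universality in the random graph process is a vertex in no $K_{\Delta+1}$ (or two such vertices, when $\Delta+1$ does not divide $n$). We have not considered $\Delta$ growing with $n$. Section~\ref{sec:robust} does not use the results of \cite{JKV,Kahn1,Kahn2}, so the case $Y=\emptyset$ of Theorem~\ref{thm:robust} gives another proof of Kahn's hitting time theorem.

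Two of our auxiliary results are probably not in their final form. In Theorem~\ref{thm:cover}, the conjecture of Campos and Cheng asks for a single logarithm of the largest edge size in place of $(\log N)^2$. Our reduction inherits this factor from Theorem~\ref{thm:CC}. In Theorem~\ref{thm:m1}, the exponent $1/\lambda$ is best possible whenever $\lambda=e(F)/(v(F)-1)$ for some graph $F$ of maximum degree at most $\Delta$, as one sees by considering linearly many disjoint copies of $F$. It would be interesting to replace the factor $n^\eps$ by a power of $\log n$.

\appendix

\section{Proof of Lemma~\ref{lem:bare}}

Let $S$ be a set of $k$ vertices and write $\mu=\mu(p)$. The expected number of copies of $K_r$ that meet $S$ is $k\mu+o(1)$, so Harris' inequality gives the lower bound in (a). Two such copies that share an edge have $i$ common vertices for some $2\le i\le r-1$, and their union has at most $2r-i-1$ vertices outside $S$. Since $p=n^{-2/r+o(1)}$, the expected number of these pairs is
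\[
 \sum_{i=2}^{r-1}O\left(n^{2r-i-1}p^{2\binom r2-\binom i2}\right)=\sum_{i=2}^{r-1}n^{-(i-1)(1-i/r)+o(1)}=o(1).
\]
Janson's inequality now gives the upper bound.

By (a), the expected number of bare vertices in $G(p_+)$ is $(1+o(1))e^{-K}=o(1)$. In $G(p_-)$ their number has mean $(1+o(1))e^K\to\infty$ and second factorial moment $(1+o(1))e^{2K}$. So (b) follows from the inequalities of Markov and Chebyshev. \qed

\section{Proof of Lemma~\ref{lem:typical}}

Write $\cG_-=\cG(\ell-\log\ell)$ and $\cG_+=\cG(2\ell)$.

\medskip\noindent\textbf{(P1).}
The expected number of isolated vertices of $\cG_+$ is $o(1)$. In $\cG_-$ their number has mean $(1+o(1))\ell$ and second factorial moment $(1+o(1))\ell^2$. So w.h.p.\ $\cG_-\subseteq\cG_*\subseteq\cG_+$. The degree bound follows from \eqref{eq:tail}.

\medskip\noindent\textbf{(P2).}
Let $u=\lfloor(r-5/4)m\rfloor$, so that $m\le u\le rm$. The edge probability of $\cG_+$ is $O(\ell/n^{r-1})$. For a suitable constant $C$, the probability that some set of $u$ vertices contains $m$ edges is therefore at most
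\[
 \Big(\frac{en}u\Big)^u\Big(\frac{eu^r}m\cdot O\Big(\frac\ell{n^{r-1}}\Big)\Big)^m\le(C\ell)^m\Big(\frac un\Big)^{(r-1)m-u}\le\Big(C\ell\Big(\frac{rm}n\Big)^{1/4}\Big)^m.
\]
The sum of this over $1\le m\le n^{1-\eta/2}$ is $o(1)$.

\medskip\noindent\textbf{(P3).}
For $u\ge j_0$ we have $\pi_0\binom ur=\Omega(u\ell^{1/r})$, whereas $\log\binom nu=O(u\log\ell)$. Chernoff's inequality and a union bound give the claim.

\medskip\noindent\textbf{(P4).}
By Chernoff's inequality, a given vertex has degree less than $\ell/8$ in $\cG_0$ with probability at most $n^{-1/32}$. Now apply Markov's inequality.

\medskip\noindent\textbf{(P5).}
Let $k=\lceil2/\eta\rceil$. The expected number of edges of $\cG_+$ through a given pair is $O(\ell/n)$, and the expected number that contain a given vertex $v$ and meet $Y-v$ is $O(\ell n^{-\eta})$. So by \eqref{eq:tail}, w.h.p.\ no pair lies in three edges of $\cG_+$, and no vertex $v$ lies in more than $k$ edges of $\cG_+$ that meet $Y-v$.

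Call a vertex \emph{small} if its degree in $\cG_-$ is less than $k+6r$. A given vertex is small with probability $\ell^{O(1)}/n$. Two given vertices are both small with probability $\ell^{O(1)}/n^2$, as one sees by counting only the edges that contain exactly one of them. Two given vertices are joined by a path of at most four edges of $\cG_+$ with probability $O(\ell^4/n)$. A given vertex outside $Y$ lies in an edge of $\cG_+$ meeting $Y$ with probability $O(\ell n^{-\eta})$. By the inequalities of Harris and Markov, w.h.p.\ the following all hold:
\begin{itemize}
\item there are at most $n^{1-\eta}/r$ small vertices;
\item no two small vertices are joined by a path of at most four edges of $\cG_+$;
\item no small vertex lies in $Y$, or in an edge of $\cG_+$ that meets $Y$.
\end{itemize}
For each small vertex choose an edge of $\cG_*$ containing it, and let $W$ be the union of the chosen edges. These edges are pairwise disjoint and avoid $Y$. A vertex $v\notin W$ is not small, and the edges of $\cG_+$ at $v$ meet at most one of the chosen edges. Hence at most $2r$ edges at $v$ meet $W$, and at most $k$ meet $Y-v$. This leaves at least $4r$ edges of $\cG_-\subseteq\cG_*$ at $v$, as required. \qed

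\end{document}
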